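# Gumbel fluctuations at the spectral edge of randomly-weighted random geometric graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the location and the limit law of the largest eigenvalue $\lambda_1$ of a Gaussian-weighted random geometric graph with $N$ nodes in the unit square and degree $k$. Simulations have suggested that $\lambda_1$ follows the Tracy–Widom law once $k\gg1$. We prove that it follows the Gumbel law whenever $(\log N)^{C_0}\le k\ll N^{3/4}$, and that its mean is $2\sqrt k+(c+o(1))k^{-1/6}[\log(N/k^{4/3})]^{2/3}$, with $c$ given by a sharp interpolation constant. The exponent $3/4$ is optimal: at $k\asymp N^{3/4}$ the limit is the value of a nonlinear variational problem driven by white noise. In both regimes the top $k^{1/10}$ eigenvalues move together, and the correlation coefficient of the two largest tends to one.

## I. Introduction

Stability, spreading and synchronization on a network depend on the top of its spectrum. When the edges carry centered Gaussian weights, the adjacency matrix is a diluted Gaussian Orthogonal Ensemble (GOE), and one may ask how much of the GOE edge behavior survives the dilution.

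Martínez-Martínez and Méndez-Bermúdez [1] studied this question numerically for Erdős–Rényi graphs and random geometric graphs (RGGs). They reported three findings for both models:

- The mean of $\lambda_1$ depends only on the average degree.
- The law of $\lambda_1$ approaches the Tracy–Widom law at large degree.
- The correlation coefficient of $\lambda_1$ and $\lambda_2$ passes from a Poisson value near $0.65$ to a GOE value near $0.53$.

For Erdős–Rényi graphs there is an extensive rigorous theory of the edge, see for example [2, 3]. For weighted RGGs we know of no limit theorem for $\lambda_1$. The edge results for band and inhomogeneous matrices in [4, 5] require a variance profile with equal row sums, which an RGG does not have. General norm inequalities do apply, but they are too coarse. The bound of [6] gives $\lambda_1\le2\sqrt k+O(\sqrt{\log N})$, and intrinsic freeness [7] locates $\lambda_1$ within $k^{1/4}(\log N)^{3/4}$. The effects studied here have size $k^{-1/6}$, up to logarithms.

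The closest earlier result is that of Chakraborty and Luh [8] for unweighted one-dimensional band graphs. There, degree fluctuations produce a linear Schrödinger operator with a white-noise potential, and Poisson statistics below a critical bandwidth. With centered weights we find a nonlinear, fourth-order problem, and the top eigenvalues cluster.

Section II defines the model, states three propositions, and derives the main results, Theorems 1–3, from them. Section III discusses their scope. The propositions are proved in Appendices A–C.

## II. Random geometric graph model

### A. Model

Let $X_1,\dots,X_N$ be independent uniform points in the unit square. Let $\epsilon_{ij}=\epsilon_{ji}$ be independent standard normal variables. As in [1],
$$A_{ii}=\sqrt2\,\epsilon_{ii},\qquad A_{ij}=\epsilon_{ij}\mathbf 1\{|X_i-X_j|\le r\}\quad(i\ne j).$$
The eigenvalues of $A$ are $\lambda_1\ge\lambda_2\ge\cdots$. We use the degree away from the boundary, $k=\pi Nr^2$, and assume throughout that
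$$(\log N)^{C_0}\le k\le C_1N^{3/4}.\tag{1}$$
Here $C_0$ is a sufficiently large absolute constant and $C_1$ is any fixed number. Set
$$\theta=(16\pi/k)^{2/3},\qquad L=\theta\sqrt N.$$
Thus $L\to\infty$ exactly when $k\ll N^{3/4}$.

A quantity is *negligible* if it is smaller than every power of $1/N$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. We write $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le(\log N)^CY$ w.o.p. for an absolute constant $C$. By (1), such logarithms are smaller than each of the small powers of $k$ used below.

We use Ehrhard's inequality [9] in the following form. If $f$ is a convex function of a Gaussian vector and $\Phi$ is the normal distribution function, then $t\mapsto\Phi^{-1}(\mathbb P(f\le t))$ is concave.

### B. Spectral density

Given the points, $H=A/\sqrt k$ is a centered Gaussian matrix with
$$\mathbb E H_{ij}H_{i'j'}=s_{ij}(\delta_{ii'}\delta_{jj'}+\delta_{ij'}\delta_{ji'}),\qquad s_{ij}=k^{-1}\mathbf 1\{|X_i-X_j|\le r\}.\tag{2}$$
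We recall the standard description of its spectral density in terms of $S=(s_{ij})$.

Consider the tree of finite sequences $(i,i_1,\dots,i_n)$, where appending $i_n$ is an edge of weight $\sqrt{s_{i_{n-1}i_n}}$. Let $\nu_i$ be the spectral measure at its root. This measure is symmetric. Its $2n$-th moment $c_{i,n}$ is the sum of $\prod_e s_e$ over plane trees with $n$ edges, with vertices labeled by nodes and root label $i$.

Let $\Lambda$ be the largest point in the supports of the $\nu_i$. For $E>\Lambda$, the vector
$$g_i(E)=\int\frac{\nu_i(dx)}{E-x}=\sum_nc_{i,n}E^{-2n-1}$$
solves $1/g+Sg=E$. Operations on vectors are entrywise.

Call $m>0$ a *supersolution at $E$* if $1/m+Sm\le E$. In that case the iterates of $x\mapsto1/(E-Sx)$, started from $0$, stay below $m$ and increase to the series. Hence $\Lambda\le E$ and $g(E)\le m$. The minimax theorem now gives Lehner's formula [10, 7]:
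$$\Lambda=\inf_{m>0}\max_i\Big(\frac1{m_i}+(Sm)_i\Big)=\max_\tau\,2\sum_i\sqrt{\tau_i(S\tau)_i},\tag{3}$$
where $\tau$ ranges over probability vectors.

Put $\delta=10^{-3}$, $\omega=k^{-1/3+\delta}$ and $n_0=\lfloor k^{1/6}\rfloor$.

**Proposition 1.** *Let $H$ have the covariance in (2), for a deterministic symmetric matrix $S$ with nonnegative entries. Assume:*

- *(S1) $s_{ij}\le1/k$, $\ \sum_js_{ij}\le1+\omega$, and $(S^{n_0})_{ij}\le C/(kn_0)$.*
- *(S2) There is a supersolution $m\le1+\omega$ at $2+\omega^2$.*
- *(S3) $\Lambda\ge2-\omega^2$.*

*Then w.o.p. $|\lambda_j(H)-\Lambda|\le k^{-2/3-\delta/2}$ for all $j\le k^{1/10}$.*

### C. Largest eigenvalue

Let $\xi$ be white noise on $\mathbb R^2$. For an open set $U$, let $\mathcal W(U)$ consist of the probability densities $w\in C_c^\infty(U)$ with finite energy
$$\mathcal E(w)=\int_{\{w>0\}}\frac{(\Delta w)^2}{w}.$$
The energy is convex and homogeneous of degree one. Define
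$$\mathcal K(U)=\sup_{w\in\mathcal W(U)}\{\langle\xi,w\rangle-\mathcal E(w)\},\qquad\gamma=\sup_{w\in\mathcal W(\mathbb R^2)}\frac{\|w\|_2^2}{\sqrt{\mathcal E(w)}}.$$
The Cauchy–Schwarz inequality gives $\|\Delta w\|_1\le\sqrt{\mathcal E(w)}$, so $|\hat w(\eta)|\le\min(1,\sqrt{\mathcal E(w)}/|\eta|^2)$. Plancherel's identity and truncated Gaussian trial functions then give
$$\frac1{8\pi}\le\gamma\le\frac1{2\pi}.$$

**Proposition 2.** *Let $a_L=(4/\gamma)^{2/3}(\log L)^{1/3}$. There are numbers $b_L\sim3(\gamma\log L/4)^{2/3}$ such that, as $L\to\infty$, for any squares $U$ of side $(1+o(1))L$,*
$$\mathbb P\big(a_L(\mathcal K(U)-b_L)\le x\big)\to\exp(-e^{-x}).$$
*Moreover, $\mathcal K(U)/b_L$ is bounded in mean square.*

Let $\Omega=(0,L)^2$ and $\Omega_{\pm\varepsilon}=(\mp\varepsilon,L\pm\varepsilon)^2$. Restrict $\xi$ to $\Omega$ and its eight neighboring translates, and subtract its average on each of the nine squares. Call the result $\xi^\circ$, and define $\mathcal K^\circ$ like $\mathcal K$ with $\xi^\circ$ in place of $\xi$.

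**Proposition 3.** *Under (1), conditions (S1)–(S3) hold w.o.p. The points can be coupled with $\xi$ so that, with $\varepsilon=k^{-1/50}$, w.o.p.*
$$\mathcal K^\circ(\Omega_{-\varepsilon})-\varepsilon\le\frac{\Lambda-2}{\theta}\le\mathcal K^\circ(\Omega_{+\varepsilon})+\varepsilon.$$

We can now prove the main result.

**Theorem 1.** *Assume (1) and $k/N^{3/4}\to0$. Set*
$$\sigma_N=(4\pi\gamma)^{2/3}k^{-1/6}(\log L)^{-1/3},\qquad E_N=2\sqrt k+\theta\sqrt k\,b_L.$$
*Then, for every real $x$,*
$$\mathbb P(\lambda_1\le E_N+\sigma_Nx)\to\exp(-e^{-x}).$$
*Both $E_N$ and $\mathbb E\lambda_1$ equal*
$$2\sqrt k+(3+o(1))(4\pi\gamma\log L)^{2/3}\,k^{-1/6}.$$

*Proof.* Apply Proposition 1 conditionally on the points. Together with Proposition 3, it shows that w.o.p.
$$\mathcal K^\circ(\Omega_{-\varepsilon})-k^{-\delta/3}\le\frac{\lambda_1-2\sqrt k}{\theta\sqrt k}\le\mathcal K^\circ(\Omega_{+\varepsilon})+k^{-\delta/3}.\tag{4}$$
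The nine subtracted averages are Gaussian with standard deviation $1/L$, and the largest of their moduli bounds $|\mathcal K^\circ-\mathcal K|$. Since $a_L(k^{-\delta/3}+1/L)\to0$ and $\sigma_N=\theta\sqrt k/a_L$, Proposition 2 gives the limit law.

The mean-square bound in Proposition 2 gives the expectation. The exceptional event in (4) contributes negligibly, because $\mathbb E\|A\|^2\le2N^2$. ∎

By convergence of types, no affine normalization of $\lambda_1$ has a Tracy–Widom limit in this range. The leading term is $2\sqrt k$. The value $\sqrt{2\langle k\rangle}$ in [1] corresponds to halving the variances.

**Theorem 2.** *If $k/N^{3/4}$ has a positive finite limit, so that $L\to L_0\in(0,\infty)$, then*
$$\frac{k^{1/6}(\lambda_1-2\sqrt k)}{(16\pi)^{2/3}}\Longrightarrow\mathcal K(\Omega)-L_0^{-2}\langle\xi,\mathbf 1_\Omega\rangle,\qquad\Omega=(0,L_0)^2.$$
*The limit is nondegenerate and is not of Gumbel type.*

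*Proof.* Define $\mathcal K_\beta$ like $\mathcal K$ with $\beta\mathcal E$ in place of $\mathcal E$. It is finite for $\beta>0$ by (B1) below. It is convex in $\beta$, hence continuous in $\beta$.

For a square $U$ of side $uL_0$, dilation gives
$$\mathcal K_\beta(U)\overset{d}=u^{-1}\mathcal K_{\beta u^{-3}}(\Omega).$$
Thus $\mathcal K_\beta(\Omega_{\pm\varepsilon})\to\mathcal K_\beta(\Omega)$ in law as $\varepsilon\to0$. The convergence also holds in probability, because the squares are nested.

In (4), a dilation replaces $L$ by $L_0$ and multiplies the two terms of the functional by factors tending to one. The mass of $w$ outside $\Omega$ is at most
$$|\Omega_{+\varepsilon}\setminus\Omega|^{1/2}\|w\|_2\le o(1)(1+\mathcal E(w)).$$
Therefore, uniformly in $w$,
$$\langle\xi^\circ,w\rangle=\langle\xi,w\rangle-L_0^{-2}\langle\xi,\mathbf 1_\Omega\rangle+o_{\mathbb P}(1)(1+\mathcal E(w)).$$
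Bound the two sides of (4) using a fixed $\beta>1$ and a fixed $\beta<1$, respectively, and then let $\beta\to1$. This proves the convergence.

The limit is finite and dominates a nondegenerate Gaussian variable, so it is not constant. By (B2), its upper tail is at most $e^{-ct^{3/2}}$, which excludes a Gumbel law. ∎

### D. Second-largest eigenvalue

**Theorem 3.** *Under (1), w.o.p.*
$$\lambda_1-\lambda_j\le2k^{-1/6-1/2000}\qquad\text{for all }j\le k^{1/10}.$$
*In the settings of Theorems 1 and 2, all these eigenvalues have the same limit law as $\lambda_1$, and the correlation coefficient of $\lambda_1$ and $\lambda_2$ tends to one.*

*Proof.* The bound follows from Propositions 1 and 3. It is of smaller order than the fluctuation scale in either theorem, which gives the common limit law.

By Fatou's lemma, $\operatorname{Var}\lambda_1$ is at least a constant times the square of that scale. The exceptional event is again negligible in mean square. Hence $\operatorname{Var}(\lambda_1-\lambda_2)=o(\operatorname{Var}\lambda_1)$, and the correlation coefficient tends to one. ∎

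## III. Conclusions and discussion

For polylogarithmic $k$ up to order $N^{3/4}$, the fluctuations of the top eigenvalues of a weighted RGG come from the positions of the nodes. Given the positions, the weights move these eigenvalues by a smaller amount. The edge is then of neither Poisson nor GOE type. It has a Gumbel maximum below $N^{3/4}$, but the following eigenvalues stay attached to that maximum. Large degree alone therefore does not produce the Tracy–Widom law, and the mean of $\lambda_1$ depends on $N$ at second order.

These statements are asymptotic and do not predict histograms at the sizes simulated in [1]. The centering $b_L$ is defined as a quantile in Appendix B, and only its leading order is explicit. We have not treated $k\gg N^{3/4}$, which includes the exact GOE at $r=\sqrt2$. Nor have we treated smaller degrees than (1) allows, the law of the gaps, or the eigenvectors.

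## Appendix A: Proof of Proposition 1

The diagram expansion and the spanning-tree bound follow [4, 5]. To handle unequal row sums, we sum the attached trees with the vector $g$. The use of Ehrhard's inequality for a lower tail is in the spirit of [11].

### 1. Bounds near the edge

Let $E_0=2+\omega^2$. By (S2), $\Lambda\le E_0$ and $g(E_0)\le1+\omega$. For $E>E_0$, the vector $u=g(E_0)-g(E)\ge0$ satisfies
$$u=g(E_0)g(E)(E-E_0+Su).$$
Its largest entry $u_*$ therefore obeys
$$u_*\le(1+\omega)(1+\omega-u_*)\big(E-E_0+(1+\omega)u_*\big),$$
which gives $u_*\le3\omega+\sqrt{E-E_0}$. By convexity,
$$|g_i'(E)|\le4(E-E_0)^{-1/2}\qquad\text{for }E\ge E_1:=E_0+\omega^2.$$

For $E=\Lambda+\kappa<E_1$, compare the integrands in $|g_i'|=\int(E-x)^{-2}\nu_i(dx)$. By (S3), $E_1-\Lambda\le3\omega^2$, so $|g_i'(E)|\le(3\omega^2/\kappa)^2|g_i'(E_1)|$. Altogether, for $0<\kappa\le1$,
$$|g_i'(\Lambda+\kappa)|\le C(\kappa^{-1/2}+\omega^3\kappa^{-2}),\qquad\tfrac14\le g_i(\Lambda+\kappa)\le1+\omega+C\omega^3/\kappa.\tag{A1}$$

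Put $\kappa_0=k^{-2/3-20\delta}$, and take $E=\Lambda+\kappa$ with $\kappa\in[\kappa_0,1]$. Define
$$T_{ij}=g_is_{ij}g_j,\qquad\Theta=\sum_{n\ge1}T^n,\qquad\psi=-g'/g.$$
By (A1), $T\le(1+C/n_0)S$, so $T^n\le CS^n$ for $n\le n_0$.

Differentiating $1/g+Sg=E$ gives $\psi=g+T\psi$, so $\Theta g\le\psi$. The row sums of $\Theta$ are thus at most
$$\Psi=C(\kappa^{-1/2}+\omega^3\kappa^{-2})\le Ck^{1/3+43\delta}.$$
Writing $\Theta=\sum_{n\le n_0}T^n+T^{n_0}\Theta$ and using (S1), we obtain
$$\max_{ij}\Theta_{ij}\le\frac Ck\Big(n_0+\frac\Psi{n_0}\Big)\le Ck^{-5/6+43\delta}.\tag{A2}$$

### 2. Upper bound

Let $p=\lfloor1/\kappa_0\rfloor$. Wick's formula expresses $\mathbb E\operatorname{tr}H^{2p}$ as a sum over all ways of gluing the sides of a $2p$-gon in pairs, with either orientation. Each gluing gives a connected one-face map with $p$ edges. Its weight is the sum of $\prod_es_e$ over all labelings of its vertices.

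Let $q\le p$ be the number of independent cycles of the map. The maps with $q=0$ are plane trees and contribute $\sum_ic_{i,p}\le N\Lambda^{2p}$.

For $q\ge1$, remove leaves repeatedly to obtain the *core*. Then suppress vertices of degree two to obtain the *scheme*, keeping one vertex if $q=1$. At the cost of a factor $2p$, shift the root to a side of a core edge leaving a scheme vertex. The map is then determined by its rooted scheme, the lengths of the subdivided edges, and one plane tree in each corner of the core.

A scheme has $v\le2q$ vertices and $v-1+q$ edges. Choose a spanning tree and cut each remaining edge into two pendant edges. The result is a rooted plane tree with at most $4q$ edges. The scheme is recovered by marking $2q$ leaves, pairing them and choosing $q$ twists. Hence there are at most $(Cq)^q$ rooted schemes.

Multiply the weights by $E^{-2p}$, one factor $1/E$ per corner, and drop the constraint on the total size. Summing the tree in a core corner with label $i$ gives $g_i$. Distributing these factors among the core edges turns $S$ into $T$. Summing the path lengths then turns $T$ into $\Theta$.

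Bound the $q$ edges outside a spanning tree by (A2), and sum the labels along that tree. The maps with $q$ cycles contribute at most
$$2pN\,E^{2p}\big(Cq\Psi^2\max\Theta\big)^q.$$
Choose $\kappa=q/p$. Then $E^{2p}\le\Lambda^{2p}e^{2q}$ and
$$q\Psi^2\le C(p+\omega^6p^4)\le Ck^{2/3+86\delta}.$$
The sum over $q$ is dominated by a geometric series of ratio $Ck^{-1/6+129\delta}=o(1)$. Therefore
$$\mathbb E\operatorname{tr}H^{2p}\le N^2\Lambda^{2p}.\tag{A3}$$
With $\kappa_1=k^{-2/3-\delta}$, Markov's inequality gives
$$\mathbb P(\|H\|>\Lambda+\kappa_1)\le e^{-\log^2N}.\tag{A4}$$

### 3. Spectral mass near the edge

Take $E=\Lambda+\kappa_0$ and let $\psi_*=\max_i\psi_i$. For $m=g(1+t\psi)$ with $t>0$, the identity $\psi=g+T\psi$ gives
$$1/m+Sm\le E-t+4t^2\psi_*^2.$$
Taking $t=1/(8\psi_*^2)$ in (3) shows that $\psi_*\ge\kappa_0^{-1/2}/4$.

Iteration gives $\psi\le Cn_0+T^{n_0}\psi$, and $n_0\ll\psi_*$. The matrix $T^{n_0}$ has bounded row sums and entries at most $C/(kn_0)$. Hence at least $ckn_0$ indices $i$ satisfy $\psi_i\ge c\psi_*$. For these indices,
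$$\int\frac{\nu_i(dx)}{(\Lambda+\kappa_0-x)^2}\ge c\kappa_0^{-1/2}=ck^{1/3+10\delta}.$$
By (A1), the region $x<\Lambda-\kappa_1$ contributes at most $4|g_i'(\Lambda+\kappa_1)|\le Ck^{1/3+5\delta}$. Thus $\nu_i([\Lambda-\kappa_1,\Lambda])\ge c\kappa_0^{3/2}$, and
$$\sum_i\nu_i([\Lambda-\kappa_1,\Lambda])\ge ck^{1/6-30\delta}\ge k^{1/8}.\tag{A5}$$

### 4. Lower bound

Let $p_1=\lfloor1/\kappa_1\rfloor$, $j_0=\lceil2k^{1/10}\rceil$ and $Y=(\lambda_{j_0}(H))_+^{2p_1}$. By (A3) and Hölder's inequality, $\mathbb E\|H\|^{4p_1}\le2\Lambda^{4p_1}$.

All terms in Wick's formula are nonnegative. Keeping the plane trees, and using (A5) and the symmetry $H\mapsto-H$, we get
$$ck^{1/8}\Lambda^{2p_1}\le\mathbb E\operatorname{tr}H^{2p_1}\le4j_0\Lambda^{2p_1}+2N\,\mathbb EY.$$
So $\mathbb EY\ge\Lambda^{2p_1}/N$. By the Paley–Zygmund inequality, with probability at least $1/(8N^2)$,
$$\lambda_{j_0}(H)>t_-:=\Lambda-2\kappa_1\log N.$$

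The function $f=j_0^{-1}\sum_{j\le j_0}\lambda_j(H)$ is convex. Put $\varphi(t)=\Phi^{-1}(\mathbb P(f\le t))$ and $t_+=\Lambda+\kappa_1$. The last estimate gives $\varphi(t_-)\le3\sqrt{\log N}$, while (A4) gives $\varphi(t_+)\ge\log N$. By concavity,
$$\varphi(2t_--t_+)\le-\tfrac12\log N.$$
Thus $f\ge\Lambda-C\kappa_1\log N$ w.o.p. For $j\le j_0/2$ we have $\lambda_j(H)\ge2f-\lambda_1(H)$, and (A4) completes the proof. ∎

## Appendix B: Proof of Proposition 2

Dividing a large box into independent boxes, with an interpolation constant governing the tail, is familiar from the white-noise Anderson Hamiltonian [12]. Here the tail and Ehrhard's inequality together give the limit law.

### 1. Smoothing

Let $\rho_h$ be the probability density proportional to $\exp(-\sqrt{1+|x/h|^2})$. Define $\Gamma_h$ by $\hat\Gamma_h=(1-\hat\rho_h)/|\eta|^2$. Then
$$\rho_h*w-w=\Gamma_h*\Delta w,\qquad\Gamma_h(x)=\Gamma_1(x/h),\qquad\Gamma_1\in H^{1/2}(\mathbb R^2).$$
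For a square $U$ of side $M$, put $Z_h=\sup_U|\rho_h*\xi|$ and $Z_h'=\sup_U|\Gamma_h*\xi|$. Simultaneously for all $w\in\mathcal W(U)$,
$$|\langle\xi,\rho_h*w\rangle|\le Z_h,\qquad|\langle\xi,w-\rho_h*w\rangle|\le Z_h'\sqrt{\mathcal E(w)}.\tag{B1}$$
By Dudley's bound and Gaussian concentration, $hZ_h$ and $Z_h'/h$ have means at most $C\sqrt{\log(2+M/h)}$ and uniformly sub-Gaussian deviations. The same holds for $\xi^\circ$, whose covariance is smaller.

In particular, $\mathcal K(U)\le Z_h+(Z_h')^2/4$. Taking $h=(\log L)^{-1/6}$, and using one fixed test function for the lower bound, proves the mean-square assertion.

### 2. Upper tail

We have $\mathcal K(U)>t$ exactly when
$$Y_t:=\sup_w\frac{\langle\xi,w\rangle}{t+\mathcal E(w)}>1.$$
The variances in this supremum are at most
$$v(t)=\max_{e>0}\frac{\gamma\sqrt e}{(t+e)^2}=\frac\gamma{16}(3/t)^{3/2}.$$
Let $t\to\infty$, with $M$ bounded below and $\log(2+M)=o(t^{3/2})$. Taking $h=t^{-1/4}$ in (B1) gives $\mathbb EY_t=o(1)$. Gaussian concentration then gives the upper bound in
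$$\log\mathbb P(\mathcal K(U)>t)=-(1+o(1))\frac8\gamma(t/3)^{3/2}.\tag{B2}$$
For the lower bound, dilate a near-optimizer for $\gamma$ so that its energy is $t/3$. Its support fits in $U$ for large $t$, and the corresponding Gaussian variable has variance arbitrarily close to $v(t)$ in ratio.

Now let $M=\log^2L$, $t_L=3(\gamma\log L/4)^{2/3}$ and $P(t)=\mathbb P(\mathcal K((0,M)^2)>t)$. By separability, $\mathcal K$ is a countable supremum of affine Gaussian variables. Ehrhard's inequality therefore shows that $\varphi=\Phi^{-1}(1-P)$ is concave. By (B2),
$$\varphi(ut_L)\sim2u^{3/4}\sqrt{\log L}\qquad(1/2\le u\le2).$$
Define $b_L$ by $P(b_L)=M^2/L^2$. Then $b_L\sim t_L$.

Convergence of concave functions implies convergence of their one-sided derivatives wherever the limit is differentiable. Hence $\varphi\varphi'\sim3\log L/t_L=a_L$ at all points $(1+o(1))t_L$. The normal tail asymptotics give
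$$P(b_L+x/a_L)\sim e^{-x}M^2/L^2.\tag{B3}$$

### 3. A gradient inequality

We need the following inequality of Bernis type:
$$\int|\nabla w|^2/w\le\sqrt{8\mathcal E(w)/3}\qquad(w\in\mathcal W(\mathbb R^2)).\tag{B4}$$
Let $v$ be $w$ plus a positive constant. Let $v_{nn}$ and $v_{tt}$ be its second derivatives along and across $\nabla v$. Put
$$I=\int\frac{|\nabla v|^4}{v^3},\qquad\alpha I=\int\frac{v_{nn}|\nabla v|^2}{v^2},\qquad\beta I=\int\frac{v_{tt}|\nabla v|^2}{v^2}.$$
Integrating the divergences of $|\nabla v|^2\nabla v/v^2$ and of $(\Delta v\,\nabla v-\nabla^2v\,\nabla v)/v$ gives
$$3\alpha+\beta=2,\qquad\int\frac{(\Delta v)^2}{v}=\int\frac{|\nabla^2v|^2}{v}+\beta I.$$
By Cauchy–Schwarz, the last expression is at least $(\alpha^2+\beta^2+\beta)I\ge3I/8$. Let the added constant tend to zero and apply Cauchy–Schwarz once more. This proves (B4).

### 4. Reduction to independent boxes

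Cover $U$ by a grid of squares of side $M$. Cover the grid lines by $O(L^2/(MM'))$ smaller squares of side $M'=\log L$, centered on the lines at spacing $M'/4$.

Choose smooth bumps $\phi_a$, varying on scale $M'$ and supported in these squares $U_a$, so that at each point of $U$ one of them equals one. Set $\zeta_a=\phi_a^4/\sum_b\phi_b^4$. Write $\Delta(\zeta_aw)=\zeta_a\Delta w+e_a$. Since $\sum_ae_a=0$, the cross terms cancel, and (B4) gives
$$\sum_a\mathcal E(\zeta_aw)=\mathcal E(w)+\sum_a\int\frac{e_a^2}{\zeta_aw}\le\mathcal E(w)+\frac{C}{M'^2}\big(1+\sqrt{\mathcal E(w)}\big).$$
By (B1) with $h=1$, near-maximizers for $\mathcal K(U)$ have energy $O_{\mathbb P}(\log L)$. Homogeneity of $\mathcal E$ now yields
$$\max_{U_a\subset U}\mathcal K(U_a)\le\mathcal K(U)\le\max_a\mathcal K(U_a)+O_{\mathbb P}((\log L)^{-3/2}).$$
The error is $o_{\mathbb P}(1/a_L)$.

Take $t=b_L+x/a_L$. A large square contains $\lfloor M/M'\rfloor^2$ disjoint small ones. By independence and monotonicity, a small square exceeds $t$ with probability at most $C(M'/M)^2P(t)$. By (B3), the probability that any small square does so is $O(M'/M)\to0$.

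The large squares are independent, and on either side of the last display there are $(1+o(1))L^2/M^2$ of them. Equation (B3) gives the Gumbel limit. ∎

## Appendix C: Proof of Proposition 3

Measure lengths in units of $r$. The points $x_i=X_i/r$ lie in $Q=(0,1/r)^2$. Add independent samples of $N$ uniform points in each of the eight neighboring squares, and let $\hat Q$ be the union of all nine squares.

Let $\mu$ give mass $\pi/k$ to each point and equal Lebesgue measure outside $\hat Q$. Put
$$V=\mu-dx,\qquad J=\pi^{-1}\mathbf 1_{B(0,1)}.$$

For a finite measure $\tau$, let $\tau'=(J*\tau)\mu$, and let $D^2=\int(\sqrt{d\tau}-\sqrt{d\tau'})^2$ be their squared Hellinger distance. Then
$$\mathcal A(\tau):=2\int\sqrt{d\tau\,d\tau'}=2|\tau|+\langle J*V,\tau\rangle-D^2.\tag{C1}$$
If $\tau$ is carried by the $x_i$, then $\tau'(\{x_i\})=(S\tau)_i$. By (3), $\Lambda$ is the maximum of $\mathcal A$ over such probability measures.

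### 1. Fluctuations of the points

For $h\in\{k^{1/7},k^{1/6}\}$, define $F_h$ by $\hat F_h=(\hat J-\hat\rho_h)/(1-\hat J)$. We use
$$1-\hat J\ge c\min(1,|\eta|^2),\qquad|\hat J|\le C(1+|\eta|)^{-3/2}.$$
The transform of $F_h-J$ is $(\hat J^2-\hat\rho_h)/(1-\hat J)$. It is $O(\min(h^2,|\eta|^{-2}))$ for $|\eta|\le1$ and $O(|\eta|^{-3})$ for $|\eta|\ge1$. Thus $\|F_h\|_2\le Ch$ and $\|F_h\|_\infty\le C\log h$, and $F_h-J$ is uniformly Hölder continuous.

The function $\chi_h=F_h*V$ satisfies
$$\chi_h-J*\chi_h=J*V-\rho_h*V.\tag{C2}$$

We claim that, uniformly on $\hat Q$,
$$J*V\prec k^{-1/2},\qquad\rho_h*V\prec k^{-1/2}/h,\qquad\chi_h\prec k^{-1/2}h,\tag{C3}$$
$$J*(\chi_hV)\prec h/k,\qquad\rho_h*((J*V)V)\prec1/k.\tag{C4}$$
We also claim that, simultaneously for all $y\in\mathbb R^2$ and all smooth $f$,
$$J*(fV)(y)\prec k^{-1/2}\max_{j\le2}\sup_{B(y,2)}|\nabla^jf|.\tag{C5}$$

Write $V=\sum_aV_a$, with one independent centered term per point. Suppose $f_a$ depends only on earlier points and $|f_a|\le\bar f$ for a deterministic $\bar f$. The martingale Bernstein inequality gives
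$$\sum_a\int f_a\,dV_a\prec k^{-1/2}\|\bar f\|_2+k^{-1}\|\bar f\|_\infty.\tag{C6}$$
This proves (C3) at each fixed location, also with any partial sum in place of $V$. It also bounds by $O_\prec(k^{-1/2})$ the $V$-measure of a unit disc intersected with a quadrant.

A union bound over a grid of mesh $N^{-10}$ makes these estimates uniform. Indeed, the continuous kernels are Hölder, and moving a disc or quadrant to the grid changes it inside a set of $(\mu+dx)$-measure $O_\prec(1/k)$ in $\hat Q$.

For (C5), cut $f$ off outside $B(y,2)$. Then write it as an integral of quadrant indicators against its mixed second derivative.

Both expressions in (C4) have the form $\sum_{a,b}\int\phi\,(F*V_b)\,dV_a$, where $\phi$ is a translate of $J$ or $\rho_h$ and $F$ is $F_h$ or $J$. For $b<a$, apply (C6) to $f_a=\phi\,F*\sum_{b<a}V_b$, with the convolution truncated at its bound from (C3). For $b>a$, reverse the order. The terms $a=b$ total at most
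$$Ck^{-1}\|F\|_\infty\int\phi\,d(\mu+dx)\prec1/k.$$
The same grid argument gives uniformity, proving (C4).

### 2. Conditions (S1) and (S2)

The bound on the row sums follows from (C3). By (C6), every cell of a grid of side $1/n_0$ has $\mu$-mass at most $(1+1/n_0)n_0^{-2}$ w.o.p.

In the sum defining $S^{n_0}$, spread each intermediate point uniformly over its cell and enlarge the disc radius to $1+3/n_0$. This bounds $(S^{n_0})_{ij}$ by $C/k$ times the supremum of the $n_0$-th convolution power of the uniform density on that disc. In the plane this supremum is $O(1/n_0)$, so (S1) holds.

For (S2), take $h=k^{1/6}$ and $m=1+\chi_h=1+O_\prec(k^{-1/3})$. By (C2)–(C4), at each $x_i$,
$$\frac1m+Sm\le\frac1m+J*(m\mu)=2+\rho_h*V+J*(\chi_hV)+O(\chi_h^2)=2+O_\prec(k^{-2/3}).$$

### 3. Coupling and local expansion

We use Tusnády's theorem [13]. The empirical distribution function $G_N$ of $N$ uniform points in $[0,1]^2$ can be coupled with a pinned Brownian sheet $B$ so that
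$$\mathbb P\Big(\sup_x\big|N(G_N(x)-x_1x_2)-\sqrt N B(x)\big|>(C\log N+t)\log N\Big)\le Ce^{-ct}.$$
Apply it independently in the nine squares, and write $\xi^\circ$ in the present units. Integration by parts gives, simultaneously for all rapidly decaying smooth $f$,
$$\langle V,f\rangle=\sqrt{\pi/k}\,\langle\xi^\circ,f\rangle+O_\prec(k^{-1}\|\partial_1\partial_2f\|_1).\tag{C7}$$

Define
$$\mathcal F(w)=\sqrt{\pi/k}\,\langle\xi^\circ,w\rangle-\mathcal E(w)/256,\qquad\ell=2^{-8/3}(k/\pi)^{1/6}.$$
Let $Q_\pm$ be $Q$ enlarged or shrunk by $\varepsilon\ell$ on each side. We have $\sqrt{\pi/k}/\ell=\ell^{-4}/256=\theta$ and $1/(r\ell)=L$. Dilation by $\ell$ therefore identifies
$$\sup_{\mathcal W(Q_\pm)}\mathcal F=\theta\,\mathcal K^\circ(\Omega_{\pm\varepsilon}).\tag{C8}$$

Apply (B1) with $h=k^{1/6}$, and use one test function supported on a disc of radius $ck^{1/6}$. It follows that both suprema in (C8) are $O_\prec(k^{-2/3})$. It also follows that any $w$ within $1/k$ of the supremum has $\mathcal E(w)\prec k^{-2/3}$.

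From now on $h=k^{1/7}$ unless stated otherwise. Note that $\varepsilon\ell/h\ge\log^2N$. If $W$ is the convolution of $\rho_h$ with a probability measure, then
$$|\nabla^jW|\le C_jh^{-j}W,\qquad W(x+y)\le e^{|y|}W(x).$$
Taylor's formula gives $J*W=W+\frac18\Delta W+O(h^{-4})W$. Since $(\sqrt{1+y}-1)^2=y^2/4+O(|y|^3)$, any function $W'=J*W+O_\prec(k^{-1/2})W$ satisfies
$$(\sqrt W-\sqrt{W'})^2=\frac{(\Delta W)^2}{256\,W}+O_\prec(k^{-11/14})W.\tag{C9}$$

### 4. Lower bound and (S3)

Choose $w\in\mathcal W(Q_-)$ within $1/k$ of the supremum of $\mathcal F$. Set $W=\rho_h*w$ and $\tau=W\mu$.

Integrating (C5) over $y$ shows that $\int f\,dV\prec k^{-1/2}\alpha$ whenever $|\nabla^jf|\le C\alpha W$ for $j\le2$. We apply this to three functions:

- $f=W$, with $\alpha=1$;
- $f=J*W-W$, with $\alpha=h^{-2}$;
- $f=(\Delta W)^2/W$, with $\alpha=h^{-4}$.

The first gives $|\tau|=1+O_\prec(k^{-1/2})$. The second, together with (C4), gives
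$$\langle J*V,\tau\rangle=\langle V,J*W\rangle+\big\langle\rho_h*((J*V)V),w\big\rangle=\langle V,W\rangle+O_\prec(k^{-11/14}).$$
By (C5), $W'=J*(W\mu)$ satisfies the hypothesis of (C9). Integrating (C9) against $\mu$ and using the third function gives
$$D^2=\mathcal E(W)/256+O_\prec(k^{-11/14}).$$

Jensen's inequality gives $\mathcal E(W)\le\mathcal E(w)$. By (B1), replacing $W$ by $w$ in the noise term costs
$$O_\prec\big(k^{-1/2}h\sqrt{\mathcal E(w)}\big)=O_\prec(k^{-29/42}).$$
The mass of $\tau$ outside $Q$ is negligible. By Cauchy–Schwarz, deleting it changes $\mathcal A(\tau)$ negligibly. Combining (C1) and (C7), and dividing by $|\tau|$, we obtain
$$\Lambda-2\ge\sup_{\mathcal W(Q_-)}\mathcal F-O_\prec(k^{-29/42}).\tag{C10}$$
In particular $\Lambda-2\ge-O_\prec(k^{-2/3})$, which proves (S3).

### 5. Upper bound

Let $\tau$ be a maximizer in (3). For either value of $h$, (C2) gives the exact identity
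$$\langle J*V,\tau\rangle=\langle\rho_h*V,\tau\rangle+\langle\chi_h,\tau-\tau'\rangle+\langle J*(\chi_hV),\tau\rangle.$$
The total variation of $\tau-\tau'$ is at most $3D$. Hence, by (C1), (C3) and (C4),
$$\Lambda-2=\langle V,\rho_h*\tau\rangle-D^2+O_\prec(k^{-1/2}hD+h/k).\tag{C11}$$
Taking $h=k^{1/6}$ and using (C10) yields $D^2\prec k^{-2/3}+k^{-1/3}D$, so $D\prec k^{-1/3}$. For $h=k^{1/7}$, the error in (C11) is therefore $O_\prec(k^{-29/42})$.

Put $W=\rho_h*\tau$ and $W'=\rho_h*\tau'$. By (C5),
$$W'(x)-J*W(x)=\int J*\big(\rho_h(x-\cdot)V\big)(y)\,\tau(dy)\prec k^{-1/2}W(x).$$
Convolution with a probability density decreases Hellinger distance. Thus (C9) gives
$$D^2\ge\mathcal E(W)/256-O_\prec(k^{-11/14}).$$
With (C7) and (C11), we get $\Lambda-2\le\mathcal F(W)+O_\prec(k^{-29/42})$.

Finally, take a smooth cutoff $\zeta$ with bounded derivatives, supported in $Q_+$ and equal to one within distance $\varepsilon\ell/2$ of $Q$. The mass of $W$ on $\{\zeta<1\}$ is negligible, and $|\Delta(\zeta^4W)|\le C\zeta^2W$. So replacing $W$ by $\zeta^4W/\int\zeta^4W$ changes the energy negligibly. By (C7), it also changes the noise term negligibly. Therefore
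$$\Lambda-2\le\sup_{\mathcal W(Q_+)}\mathcal F+O_\prec(k^{-29/42}).\tag{C12}$$
Since $29/42=2/3+1/42$, equations (C8), (C10) and (C12) prove the proposition. ∎
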